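\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem{defi}{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator*{\Avg}{Avg}

\title{The prime rotation is Poissonian on a winning set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hauke-Treuer conjectured that for every badly approximable $\alpha$, the prime rotation $(p_n\alpha)_{n\in\N}$ mod $1$ has Poissonian correlations of all orders, and hence Poissonian gaps. We prove unconditionally that this holds for an absolute winning set of badly approximable $\alpha$. This set has Hausdorff dimension $1$ and meets every uniformly perfect set, for instance the set of numbers with partial quotients $1$ and $2$. The same is true for every set of primes of positive lower relative density. Apart from Chebyshev's estimate, the only information used about the primes is an upper bound sieve. We turn this upper bound into asymptotic formulae by means of a theorem on projections of planar point processes.
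\end{abstract}

\section{Introduction and statement of results}

Let $(x_n)_{n\in\N}$ be a sequence in $\R/\Z$ and let $k\ge2$. The sequence has \emph{Poissonian correlations of order $k$} if for every axis-parallel rectangle $\bm R\subset\R^{k-1}$,
\[
R_k(\bm R,N):=\frac1N\#\Big\{n_1,\dots,n_k\le N\text{ distinct}:(x_{n_1}-x_{n_2},\dots,x_{n_1}-x_{n_k})\in\frac{\bm R}N+\Z^{k-1}\Big\}\longrightarrow\vol(\bm R)
\]
as $N\to\infty$. We call the sequence \emph{Poissonian} if this holds for all $k\ge2$. The gaps between the first $N$ points of a Poissonian sequence, multiplied by $N$, have the limiting density $e^{-t}$ \cite[Appendix A]{KR}, just as for independent uniform random points.

A central problem is to establish such behaviour for $x_n=a_n\alpha$, where $(a_n)$ is a natural sequence of integers. Rudnick and Sarnak \cite{RS} conjectured it for $a_n=n^d$, $d\ge 2$, when $\alpha$ is \emph{badly approximable}, that is, $\inf_{q\ge1}q\|q\alpha\|>0$. Lutsko, Rome and Technau \cite{LRT} recently obtained the correlations of order $k$ for a set of badly approximable $\alpha$ of Hausdorff dimension $1$, provided that $d$ is large in terms of $k$. All orders are known for lacunary $(a_n)$ and almost all $\alpha$ \cite{RZ}.

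Hauke-Treuer \cite{H} obtained all orders for every badly approximable $\alpha$ when $(a_n)$ enumerates the integers $a$ with $P^-(a)>a^{r(a)}$. Here $P^-$ is the least prime factor, and $r$ decreases to $0$, not too quickly. The condition $r\to0$ is what allows the sieve to count tuples asymptotically, and it excludes the primes $p_1<p_2<\dots$. For these he posed the following problem.

\begin{conj}[Poissonian prime rotation, \cite{H}]
The sequence $(p_n\alpha)_{n\in\N}$ is Poissonian for every badly approximable $\alpha$.
\end{conj}

Some Diophantine assumption is needed: Walker \cite{W} showed that already the case $k=2$ fails for Lebesgue-almost every $\alpha$. As far as we know, not a single badly approximable $\alpha$ was known to satisfy the conjecture, even for $k=2$. We prove the conjecture, for all orders at once, for a set of $\alpha$ that is large in the same sense as the set of badly approximable numbers itself.

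\begin{defi}
A non-empty closed set $F\subseteq\R$ is \emph{uniformly perfect} if there are $\lambda,\rho_0\in(0,1)$ such that for all $z\in F$ and $0<\rho\le\rho_0$, some $z'\in F$ satisfies $\lambda\rho\le|z-z'|\le\rho$.
\end{defi}

\begin{thm}\label{main}
Let $\mathcal G$ be the set of badly approximable $\alpha$ for which $(p_n\alpha)_{n\in\N}$ has Poissonian correlations of all orders, and consequently Poissonian gaps. Then $\mathcal G$ meets every uniformly perfect set. Moreover, $\mathcal G$ is absolute winning in the sense of McMullen \cite{McM}, and $\dim_H(\mathcal G\cap F)=\dim_HF$ for every Ahlfors regular set $F\subseteq\R$ of positive dimension.
\end{thm}

In particular, $\mathcal G$ is winning for Schmidt's game and $\dim_H\mathcal G=1$. It has full dimension in the middle-third Cantor set, and in the set of numbers whose partial quotients lie in any given finite alphabet with at least two letters. For any $T$, the Golden Ratio $[1;1,1,\dots]$ can be moved into $\mathcal G$ by changing some of the partial quotients in positions $T,2T,3T,\dots$ from $1$ to $2$.

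Theorem \ref{main} is a special case of the following result.

\begin{thm}\label{general}
Let $\vartheta\in(0,1]$, and let $2\le a_1<a_2<\dots$ be integers with
\begin{equation}\label{hyp}
P^-(a_n)\ge a_n^{\vartheta}\qquad\text{and}\qquad a_n\le C_0\,n\log n\qquad(n\ge2)
\end{equation}
for some constant $C_0$. Then Theorem \ref{main} holds with $a_n$ in place of $p_n$.
\end{thm}

This covers every set of primes of positive lower relative density, however irregular. It also covers rough numbers with a constant exponent $r=\vartheta<1$. Countable intersections of absolute winning sets are absolute winning \cite{McM}, so a single $\alpha$ can be chosen for countably many such sequences.

\subsubsection*{Remarks on the theorems and related works}

The correlations of $(p_n\alpha)$ with $p_n\le x$ count prime tuples whose differences lie in a Bohr set with about $\log x$ elements. This is the scale of Gallagher's Poisson law for primes in short intervals \cite{Gal}, which is conditional on the Hardy--Littlewood conjectures. Averaging over $\alpha$ does not bring the problem within reach of results on almost all tuples such as \cite{GT}. Indeed, if $\alpha$ runs through an Ahlfors regular set of dimension $\delta$ with uniformly bounded partial quotients, only $x^{2\delta+o(1)}$ differences occur, and $\delta$ may be arbitrarily small. Our proof does not evaluate the number of prime tuples for any individual pattern.

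We do not prove the conjecture for any prescribed $\alpha$, such as the Golden Ratio. That would require more than \eqref{hyp}. For any irrational $\alpha$, the primes with $\{p\alpha\}<1/2$ satisfy \eqref{hyp} by Vinogradov's theorem. Their multiples of $\alpha$ are not uniformly distributed, and therefore do not have Poissonian pair correlations \cite{ALP}. So exceptional $\alpha$ have to be allowed in Theorem \ref{general}.

\subsection{Projections of point processes}

The passage from upper bounds to asymptotics is made by a result that involves no arithmetic. Let $\Sigma=[0,1]\times\R$. For $z=(u,y)\in\Sigma$ and $s\in\R$, put $\pi_sz=y+su$. We write $\sum^{\ne}$ for a sum over tuples with distinct entries, and $|\omega\wedge\omega'|$ for the length of the longest common prefix of two words.

\begin{defi}
A point process $\xi$ on $\Sigma$ is \emph{$C$-bounded} if its law is invariant under vertical translations and, for all $m\ge1$ and all Borel $F\ge0$,
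\begin{equation}\label{bounded}
\E\sum^{\ne}_{z_1,\dots,z_m\in\xi}F(z_1,\dots,z_m)\le(Cm)^m\int_{\Sigma^m}F.
\end{equation}
A \emph{$(K,\kappa)$-tree of depth $r$} is a family of reals $(s_\omega)_{\omega\in\{0,1\}^r}$ with $|s_\omega|\le\kappa K^r$ and
\[
\kappa^{-1}K^{j}\le|s_\omega-s_{\omega'}|\le\kappa K^{j},\qquad j=r-|\omega\wedge\omega'|,\quad\omega\ne\omega'.
\]
\end{defi}

\begin{thm}[Projection theorem]\label{proj}
For all integers $K\ge3$ and $k\ge1$ there is $c>0$ with the following property. Let $C,\kappa\ge1$ and $\eps>0$, and let $\psi,f_1,\dots,f_k\in C_c(\R)$ be real with $\int\psi=0$. If $r$ is large enough in terms of these data, then for every $C$-bounded $\xi$ and every $(K,\kappa)$-tree of depth $r$, at most $2^{(1-c)r}$ words $\omega$ satisfy
\[
\Big|\E\sum^{\ne}_{z_0,\dots,z_k\in\xi}\psi(\pi_{s_\omega}z_0)\prod_{i=1}^kf_i(\pi_{s_\omega}z_i)\Big|>\eps .
\]
\end{thm}

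Thus in most projections, the position of a point at unit scale is almost uncorrelated with the positions of its neighbours. This is related to Davidson's question whether a stationary line process without parallel lines must be a mixture of Poisson processes. Papangelou \cite{Pa} gave a positive answer under a regularity assumption, and Kallenberg \cite{Ka} found a counterexample coming from lattices. That question concerns processes invariant under the shears $(u,y)\mapsto(u,y+su)$. Theorem \ref{proj} assumes no shear invariance and allows a very sparse set of slopes.

\section{Proof strategy and notation}

Fix a sequence satisfying \eqref{hyp}. For large $N$ put
\[
L=C_0\log N,\qquad x=NL,
\]
so that $a_N\le x$. With $\beta$ uniformly distributed in $[0,1]$, consider the point process
\[
\xi_N^\alpha=\Big\{\Big(\frac{a_n}x,\ N(a_n\alpha+\beta+\ell)\Big):n\le N,\ \ell\in\Z\Big\}\subset\Sigma .
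\]
Its law is invariant under vertical translations, and its second coordinates carry the correlations of $(a_n\alpha)_{n\le N}$. Replacing $\alpha$ by $\alpha+s/(Nx)$ replaces the second coordinate of $z$ by $\pi_sz$. Hence the correlations at nearby values of $\alpha$ belong to different projections of one planar process. For badly approximable $\alpha$, the sieve shows that all limits of $\xi_N^\alpha$ are $C$-bounded (Section \ref{sec_sieve}).

Theorem \ref{proj} is proved in Section \ref{sec_proj}. Put $S=K^r$ and consider a window of area about $S$, which holds about $S$ points. Suppose that many projections are biased. Then a point can be recognized from the pattern of its neighbours in these projections. We show that the locations displaying such a pattern have total area at most $S^\eta$, where $\eta>0$ is as small as we like. Since the pattern is an average over many projections, it can be evaluated from a sample of only $m=S^{1-3\eta/2}$ points. So $m$ points confine a positive proportion of all the others to a region of relative area $S^{\eta-1}$. This gains more than the factor of about $m$ per point that is lost in \eqref{bounded}, which is a contradiction.

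Theorem \ref{proj} says nothing about fluctuations of the density over distances much longer than the mean gap. In Section \ref{sec_proof} we control those by a mean value estimate. We then choose $\alpha$ so as to avoid the exceptional parameters for all $N$ simultaneously.

Several ingredients have precedents. Upper bound sieves on Bohr sets were used for $(p_n\alpha)$ by Hauke and Kowalski \cite{HK}, and Lemma \ref{sing} is a uniform upper bound version of the Key Lemma of \cite{H}. Recovering a configuration from a random sample follows the argument of Katz and Trevisan for locally decodable codes \cite{KT}. Lemma \ref{thin} is in the spirit of $L^2$-flattening for uniformly perfect measures \cite{RoSh}, although its proof is different. Lemma \ref{avoid} is a potential function argument of the kind used in \cite[Appendix C]{FSU}.

\subsubsection*{Notation}
We write $e(t)=e^{2\pi it}$, $\widehat f(t)=\int f(y)e(-ty)\,dy$, and $\|t\|$ for the distance from $t$ to $\Z$. The symbol $|\cdot|$ denotes length, area or cardinality as appropriate, and $\Avg$ is the arithmetic mean over a finite set. For $\gamma\in(0,1)$ we put
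\[
\Bad(\gamma)=\{\alpha\in\R:q\|q\alpha\|\ge\gamma\text{ for all }q\in\N\}.
\]

\section{Sieve estimate}\label{sec_sieve}

In this section $m\in\N$ and $\gamma$ are fixed and $N\to\infty$. Let $\mathcal A=\{a_n:n\in\N\}$ and $Y=x^{\vartheta/(12m)}$. For $\bm h=(h_1,\dots,h_m)\in\Z^m$, let $\nu(p)$ be the number of classes modulo $p$ occupied by the $h_i$, and put
\[
\fS_w(\bm h)=\prod_{p\le w}\Big(1-\frac{\nu(p)}p\Big)\Big(1-\frac1p\Big)^{-m}.
\]

\begin{lem}\label{sieve}
Let $C_1=24C_0/\vartheta$. Uniformly in $\bm h$ and in the interval $J$,
\[
\#\{a\in J:a+h_1,\dots,a+h_m\in\mathcal A\}\le(C_1m)^m\,\fS_Y(\bm h)\frac{|J|}{L^m}+O(x^{2/3}).
\]
\end{lem}

\begin{proof}
Elements of $\mathcal A$ larger than $\sqrt x$ have no prime factor $p\le Y$. So all but $O(\sqrt x)$ of the counted integers avoid $\nu(p)$ classes modulo each $p\le Y$, and we may assume that $\nu(p)<p$ for these $p$. By the large sieve \cite[Theorem 7.14]{IK}, the number of such integers in $J$ is at most $(|J|+1+x^{2/3})/G$, where
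\[
G=\sum_{q}\prod_{p\mid q}\frac{\nu(p)}{p-\nu(p)}
\]
and $q\le x^{1/3}$ runs through the squarefree numbers with all prime factors at most $Y$.

Form a random squarefree $q$ by including each $p\le Y$ independently with probability $\nu(p)/p$. Then $\E\log q\le m(\log Y+O(1))\le\frac16\log x$. Hence
\[
G\prod_{p\le Y}\Big(1-\frac{\nu(p)}p\Big)=\Prob[q\le x^{1/3}]\ge\frac12 .
\]
The claim follows from $\prod_{p\le Y}(1-1/p)\le1/\log Y\le12mC_0/(\vartheta L)$.
\end{proof}

For $\alpha\in\Bad(\gamma)$ and $1\le H\le N$, consider the lattice
\[
\Lambda_H=\Big\{v=\Big(\frac h{HL},\ H(h\alpha+\ell)\Big):h,\ell\in\Z\Big\}
\]
of covolume $1/L$, and write $h=h(v)$. If $h(v)\neq0$, the product of the coordinates of $v$ is at least $\gamma/L$ in absolute value. All other non-zero vectors have length at least $1$. Therefore $\Lambda_H$ has a reduced basis with both lengths $\asymp L^{-1/2}$. The homomorphism $h\colon\Lambda_H\to\Z$ is onto. For a fixed rectangle $B$, a fixed $q$, all primes $p$ and all $b\in\Z$, it follows that
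\begin{align}
\#\{v\in\Lambda_H\cap B:h(v)\equiv b\bmod q\}&=|B|L/q+O(\sqrt L),\label{equi}\\
\#\{v\in\Lambda_H\cap B:h(v)\equiv b\bmod p\}&\ll L/p+\sqrt L.\label{upper}
\end{align}
For \eqref{upper}, note that $p\nmid h(v)$ for one of the two basis vectors, and fix the coefficient of the other.

\begin{lem}\label{sing}
Fix rectangles $B_2,\dots,B_m\subset\R^2$ of positive area. Uniformly in $\alpha\in\Bad(\gamma)$ and $1\le H\le N$,
\[
\sum_{v_2,\dots,v_m}\fS_Y(\bm h)\le(1+o(1))L^{m-1}\prod_{i=2}^m|B_i|,
\]
where the sum is over those $v_i\in\Lambda_H\cap B_i$ for which $\bm h=(0,h(v_2),\dots,h(v_m))$ has distinct entries.
\end{lem}

\begin{proof}
Each value of $h$ is taken $O(1)$ times on $B_i$. So by \eqref{equi}, the sum has $(1+o(1))L^{m-1}\prod|B_i|$ terms. Choose one uniformly at random. Put
\[
\Delta=\prod_{i<j}|h_i-h_j|,\qquad t_w=\sum_{p>w,\ p\mid\Delta}\frac1p .
\]
All prime factors of $\Delta$ are $O(x)$, so \eqref{upper} gives
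\[
\E t_w\ll\frac1w+\frac{\log\log x}{\sqrt L}\ll\frac1w\qquad(2\le w\le L^{1/3}).
\]
The factor of $\fS_Y$ at $p$ is at most $e^{2m/p}$, and it is at most $1$ if $p\nmid\Delta$. Hence $\fS_Y\ll(\log w)^{2m}e^{2mt_w}$ for all $w\ge 2$. As $\Delta$ has $O(L)$ prime factors, $\fS_Y\ll(\log L)^{2m}$ always holds. For $w\le L^{1/3}$ we have $\fS_Y\ll(\log w)^{2m}$ outside an event of probability $O(1/w)$. Summing over dyadic $w$ shows that $\E\fS_Y^2\ll1$.

Now fix $w$. By \eqref{equi}, $(h_2,\dots,h_m)$ equidistributes modulo $\prod_{p\le w}p$. The mean of $1-\nu(p)/p$ over all residues is $(1-1/p)^m$, so $\E\fS_w\to1$. Splitting according to whether $t_w\le w^{-1/2}$ and applying Cauchy--Schwarz, we get
\[
\E\fS_Y\le e^{2m/\sqrt w}(1+o(1))+O(w^{-1/4}).
\]
Letting $w\to\infty$ finishes the proof.
\end{proof}

\begin{prop}\label{input}
The following hold uniformly in $\alpha\in\Bad(\gamma)$.
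\begin{itemize}
\item[(i)] For $1\le H\le N$, the number of pairs $n,n'\le N$ with $|a_n-a_{n'}|\le HL$ and $\|(a_n-a_{n'})\alpha\|\le1/H$ is $O(N)$.
\item[(ii)] For fixed non-negative $F\in C_c(\Sigma^m)$,
\[
\E\sum^{\ne}_{z_1,\dots,z_m\in\xi_N^\alpha}F(z_1,\dots,z_m)\le(C_1m)^m\int_{\Sigma^m}F+o(1).
\]
\end{itemize}
\end{prop}

\begin{proof}
In (i), each difference $a_n-a_{n'}$ equals $h(v)$ for some $v\in\Lambda_H\cap[-1,1]^2$. Lemmas \ref{sieve} and \ref{sing} with $m=2$ bound the count by $O(N+L\cdot x/L^2+Lx^{2/3})=O(N)$.

In (ii), use the coordinates $z_1$ and $v_i=z_i-z_1$. By upper Riemann sums, it suffices to treat the indicator function of a product $B_1\times\dots\times B_m$ of rectangles in these coordinates. Write $B_1=J\times J'$. A contributing tuple has $z_1=(a/x,y)$ with $a\in\mathcal A\cap xJ$, and $v_i\in\Lambda_N\cap B_i$ with $a+h(v_i)\in\mathcal A$. The entries of $\bm h$ are distinct for large $N$, because distinct points with the same first coordinate are at distance at least $N$. For each $a$, the expected number of points $(a/x,y)$ with $y\in J'$ is at most $|J'|/N$. So the expectation is at most
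\[
\frac{|J'|}N\sum_{v_2,\dots,v_m}\Big((C_1m)^m\fS_Y(\bm h)\frac{x|J|}{L^m}+O(x^{2/3})\Big)\le(C_1m)^m\prod_{i=1}^m|B_i|+o(1).\qedhere
\]
\end{proof}

\section{Projections in a sparse set of directions}\label{sec_proj}

Throughout this section, $(s_\omega)$ is a $(K,\kappa)$-tree of depth $r$ with an integer $K\ge3$, and
\[
S=K^r,\qquad\pi_\omega=\pi_{s_\omega},\qquad W=[0,1]\times[-3\kappa S,3\kappa S].
\]

\subsection{Prerequisites -- band-limited functions}

\begin{lem}\label{zeros}
Let $B\ge1$ and let $\chi$ be a real Schwartz function. Let $\mathcal F$ be the family of continuous $\Delta\colon\R\to\R$ with Fourier transform supported in $[-B,B]$ and
\[
|\Delta(v)|\le B(1+|v|),\qquad\int\Delta\chi\ge1/B .
\]
There is $Z\in\N$ with the following property. For every $\rho>0$ there is $\tau>0$ such that for all $\Delta\in\mathcal F$, the set $\{v\in[-1,1]:|\Delta(v)|\le\tau\}$ can be covered by $Z$ intervals of length $\rho$.
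\end{lem}

\begin{proof}
We have $\Delta=\Delta*\varphi$ for a fixed $\varphi$ with $\widehat\varphi\in C_c^\infty(\R)$. So the members of $\mathcal F$ extend to entire functions that are uniformly bounded on compact sets. By Montel's theorem, every sequence in $\mathcal F$ has a locally uniformly convergent subsequence. By dominated convergence, its limit $\Delta$ satisfies $\int\Delta\chi\ge1/B$, so it is not identically zero. Hurwitz's theorem now shows that the number of zeros in the disc $|v|\le2$ is bounded on $\mathcal F$, say by $Z$.

We claim that for small $\tau$, the set in question lies within distance $\rho/2$ of these zeros. Otherwise there are $\Delta_l\to\Delta$ and $v_l\to v\in[-1,1]$ with $\Delta_l(v_l)\to0$, where $v_l$ has distance more than $\rho/2$ from the zeros of $\Delta_l$ in the disc. Then $\Delta(v)=0$, which contradicts Hurwitz's theorem.
\end{proof}

\subsection{Where many projections agree}

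For a function $g$ on $\R$, put $g^*(t)=\sup_{h\in\R}|g(t+h)|/(1+|h|)$. In the next lemma, orthogonality alone would save only a factor of about $2^r$ over the area of $W$. We need to save almost $K^r$.

\begin{lem}[Key Lemma]\label{thin}
For every $\eta>0$ there is $c\in(0,1/2)$ such that the following holds for all $\eps>0$ and $b,M\ge1$, once $r$ is large in terms of $\eta,K,\kappa,\eps,b,M$. Let $E\subseteq\{0,1\}^r$ with $|E|\ge2^{(1-c)r}$. For $\omega\in E$, let $g_\omega$ be a real Schwartz function with $\widehat g_\omega$ supported in $\{1/b\le|t|\le b\}$. Then
\[
U=\Big\{z\in W:\ \Avg_{\omega\in E}g_\omega(\pi_\omega z)\ge\eps,\quad\Avg_{\omega\in E}g_\omega^*(\pi_\omega z)^2\le M\Big\}
\]
has area at most $S^\eta$.
\end{lem}

\begin{proof}
Let $\mathsf h(t)=-t\log t-(1-t)\log(1-t)$. Choose $\zeta\in(0,1/4)$ with $\mathsf h(2\zeta)+3\zeta<\eta$, and an integer $T_1$ with $K^{T_1}\ge2b^2\kappa^2$. Put
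\[
c=\zeta/20,\qquad p=\eps^2/(16M),\qquad M'=M/p .
\]
For non-empty $I\subseteq E$ let
\[
D_I(z)=\Avg_{\omega\in I}g_\omega(\pi_\omega z),\qquad Q_I(z)=\Avg_{\omega\in I}g_\omega^*(\pi_\omega z)^2 .
\]
For $\omega\in E$, let $I_j=I_j(\omega)$ consist of the words in $E$ that share their first $r-j$ letters with $\omega$. Thus $I_0=\{\omega\}$ and $I_r=E$. For $0\le j\le r-T_1$ put $I_j'=I_{j+T_1}\setminus I_{j+T_1-1}$. We call such a level $j$ \emph{good for $(z,\omega)$} if $I'_j\ne\emptyset$ and
\begin{equation}\label{good}
D_{I_j}(z)\ge\eps/2,\qquad Q_{I_j}(z),\,Q_{I_j'}(z)\le4M',\qquad|D_{I_j}(z)-D_{I_j'}(z)|\le\tau .
\end{equation}
The constant $\tau>0$ is chosen in Step 1 and does not depend on $r$.

\medskip\noindent\emph{Step 1: a good level localizes $z$.}
Fix $\omega\in E$ and $t\in\R$, and parametrize the line $\pi_\omega z=t$ by $z(u)=(u,t-s_\omega u)$. Suppose that $j$ is good for $(z(u_0),\omega)$. Put
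\[
\Gamma(v)=D_{I_j}(z(u_0+K^{-j}v)),\qquad\widetilde\Gamma(v)=D_{I_j'}(z(u_0+K^{-j}v)),\qquad v\in\R .
\]
Both are averages of functions $g_{\omega'}(\pi_{\omega'}z(u_0)+\lambda v)$ with $\lambda=(s_{\omega'}-s_\omega)K^{-j}$. We have $|\lambda|\le\kappa$ for $\omega'\in I_j$, and $\kappa^{-1}K^{T_1}\le|\lambda|\le\kappa K^{T_1}$ for $\omega'\in I_j'$. So the frequencies of $\Gamma$ are at most $b\kappa$ in absolute value, while those of $\widetilde\Gamma$ lie between $2b\kappa$ and $b\kappa K^{T_1}$.

Fix a real even Schwartz function $\chi$ with $\widehat\chi=1$ on $[-b\kappa,b\kappa]$ and $\widehat\chi=0$ outside $(-2b\kappa,2b\kappa)$. By the first two conditions in \eqref{good}, the function $\Delta=\Gamma-\widetilde\Gamma$ satisfies
\[
\int\Delta\chi=\Gamma(0)\ge\eps/2,\qquad|\Delta(v)|\le4\sqrt{M'}\,(1+\kappa K^{T_1}|v|).
\]
Hence Lemma \ref{zeros} applies with a constant $B$ that depends on neither $r$ nor $\tau$. Let $Z$ be the resulting integer, choose $T\in\N$ with $Z\le K^{\zeta T}$, and let $\tau$ be the value belonging to $\rho=K^{-T}$. The last condition in \eqref{good} now gives:
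\begin{itemize}
\item[$(*)$] The $u$ with $|u-u_0|\le K^{-j}$ for which $j$ is good for $(z(u),\omega)$ can be covered by $Z$ intervals of length $K^{-j-T}$.
\end{itemize}

\noindent\emph{Step 2: many good levels are rare.}
Keep $\omega$ and $t$ fixed. Let $\mathcal J\subseteq\{0,\dots,r-1\}$ have at least $(1-2\zeta)r$ elements, and consider the set of $u\in[0,1]$ for which all $j\in\mathcal J$ are good. Let $\ell_j$ be the least total length of a cover of this set by intervals of length $K^{-j}$. Then $\ell_0\le1$ and $\ell_{j+1}\le\ell_j$, and $(*)$ gives
\[
\ell_{j+T}\le K^{-(1-\zeta)T}\ell_j\qquad(j\in\mathcal J).
\]
Some residue class modulo $T$ contains at least $|\mathcal J|/T$ elements of $\mathcal J$. So our set has measure at most $K^{-(1-\zeta)|\mathcal J|}\le S^{-1+3\zeta}$.

There are at most $e^{\mathsf h(2\zeta)r}\le S^{\mathsf h(2\zeta)}$ choices of $\mathcal J$, and $|\pi_\omega z|\le4\kappa S$ on $W$. Integrating over $t$, we find that
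\[
U_\omega=\{z\in W:\text{at least }(1-2\zeta)r\text{ levels are good for }(z,\omega)\}
\]
has area $O(S^{\mathsf h(2\zeta)+3\zeta})$.

\medskip\noindent\emph{Step 3: most nodes split evenly.}
For $i\ge1$, the node $I_i$ splits into two parts according to the next letter, with proportions $\theta$ and $1-\theta$, say. Call the node \emph{unbalanced} if $\theta\notin[1/4,3/4]$. Let $n(\omega)$ be the number of unbalanced nodes among $I_1(\omega),\dots,I_r(\omega)$.

The quantity $\sqrt{\theta/2}+\sqrt{(1-\theta)/2}$ is at most $1$, and it is less than $1/1.03$ at an unbalanced node. The proportions along the path to any $\omega\in E$ have product $1/|E|$. Induction along the tree therefore gives
\[
\sum_{\omega\in E}\frac{1.03^{n(\omega)}}{\sqrt{2^r|E|}}\le1,\qquad\text{and so}\qquad\Avg_{\omega\in E}1.03^{n(\omega)}\le2^{cr/2}.
\]
Since $2^{1/40}<1.03$, the proportion of $\omega\in E$ with $n(\omega)>\zeta r$ is at most $p$ for large $r$.

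\medskip\noindent\emph{Step 4: points of $U$ have many good levels.}
Fix $z\in U$ and choose $\omega\in E$ uniformly at random. As $j$ decreases from $r$ to $0$, both $D_j=D_{I_j}(z)$ and $Q_j=Q_{I_j}(z)$ are martingales. We have $D_r\ge\eps$ and $\E D_0^2\le Q_r\le M$. Stopping the first martingale when it falls below $\eps/2$ shows that
\[
\eps\le\eps/2+\big(M\,\Prob[\min\nolimits_jD_j\ge\eps/2]\big)^{1/2},
\]
so this probability is at least $4p$. By the maximal inequality, $\Prob[\max_jQ_j>M']\le p$. By orthogonality of the increments, $\Prob[\sum_j(D_j-D_{j-1})^2>M']\le p$. Hence with probability at least $p$ we have simultaneously
\[
\min_jD_j\ge\eps/2,\qquad\max_jQ_j\le M',\qquad\sum_j(D_j-D_{j-1})^2\le M',\qquad n(\omega)\le\zeta r .
\]

Take such an $\omega$, and a level $j$ for which $i=j+T_1\le r$ and $I_i$ is balanced. Then $|I_j'|\ge|I_i|/4$. This gives $Q_{I_j'}(z)\le4M'$ and $|D_{I_j'}(z)-D_{i-1}|\le4|D_i-D_{i-1}|$, whence
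\[
|D_j-D_{I_j'}(z)|\le4\sum_{j<l\le j+T_1}|D_l-D_{l-1}| .
\]
The right-hand side exceeds $\tau$ for at most $16T_1^2M'/\tau^2$ values of $j$. So all but $\zeta r+O(1)$ levels are good, and $z\in U_\omega$ if $r$ is large.

We conclude that $p|U|\le\Avg_{\omega\in E}|U_\omega|\ll S^{\mathsf h(2\zeta)+3\zeta}$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{proj}}

Put $\delta=\log2/\log K$ and $\eta=\delta/(32k)$, and take $c$ from Lemma \ref{thin}. Denote the expectation in the theorem by $\cT_\omega$ and its sign by $\sigma_\omega$. Suppose that $E=\{\omega:|\cT_\omega|>\eps\}$ has more than $2^{(1-c)r}$ elements. In particular $|E|\ge S^{\delta/2}$. We derive a contradiction for large $r$. All constants below depend only on the data fixed in the theorem, and not on $r$, $\xi$ or the tree. Let the $f_i$ be supported in $[-A,A]$.

\medskip\noindent\emph{Step 1: reductions.}
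Shears preserve area, so \eqref{bounded} gives $|\cT_\omega|\ll\|\psi\|_1$ for every integrable $\psi$. By approximation in $L^1$, we may replace $\psi$ by a real Schwartz function with $\widehat\psi$ supported in some $\{1/b\le|t|\le b\}$, retaining $\sigma_\omega\cT_\omega\ge\eps/2$ on $E$. This is where $\int\psi=0$ is used.

Divide $[0,1]$ into $q$ equal intervals $V$, and let $V^+$ be the $1/q$-neighbourhood of $V$. Write $z_i=(u_i,y_i)$. Let $\cT^V_\omega$ be the part of $\cT_\omega$ with $u_0\in V$ and $u_1,\dots,u_k\notin V^+$. By \eqref{bounded}, $\cT_\omega=\sum_V\cT_\omega^V+O(1/q)$. So for a suitable constant $q$, some $V$ satisfies
\begin{equation}\label{biasV}
\Avg_{\omega\in E}\sigma_\omega\cT_\omega^V\ge\frac\eps{4q}.
\end{equation}
Let $W_V=\{(u,y)\in W:u\in V\}$ and $\xi'=\{(u,y)\in\xi\cap W:u\notin V^+\}$.

\medskip\noindent\emph{Step 2: $\xi'$ predicts the points in $W_V$.}
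Put $w(t)=1/(1+t^2)$ and
\[
G_\omega(t)=\bm1_{[0,S]}(t)\sum^{\ne}_{z_1,\dots,z_k\in\xi'}\prod_{i=1}^kf_i(\pi_\omega z_i-t),\qquad
\widetilde G_\omega(t)=\sum^{\ne}_{z_1,\dots,z_{2k}\in\xi'}\prod_{i=1}^{2k}\bm1_{[-A,A]}(\pi_\omega z_i-t).
\]
Let $g_\omega=\sigma_\omega\,\psi*G_\omega$ and
\[
D(z)=\Avg_{\omega\in E}g_\omega(\pi_\omega z),\qquad Q(z)=\Avg_{\omega\in E}\,(w*\widetilde G_\omega)(\pi_\omega z).
\]
We have $G_\omega^2\ll1+\widetilde G_\omega$ and $|\psi(t+h)|\ll(1+h^2)w(t)$. Cauchy--Schwarz therefore gives
\begin{equation}\label{DQ}
D(z)^2\le\Avg_{\omega\in E}g_\omega^*(\pi_\omega z)^2\ll1+Q(z).
\end{equation}

Every $z\in\Sigma$ with $\pi_\omega z\in[-A,S+A]$ lies in $W$. By translation invariance, the expected sum of $D(z)$ over $z\in\xi\cap(V\times\R)$ is thus $S$ times the left-hand side of \eqref{biasV}. The points outside $W$ contribute $O(S\int_{|t|\ge S}|\psi|)=O(1)$. Together with \eqref{bounded} for $m=2k+1$, this yields
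\[
\E\sum_{z\in\xi\cap W_V}D(z)\gg S,\qquad\E\sum_{z\in\xi\cap W_V}(1+Q(z))\ll S .
\]
In the first sum, the points with $D(z)<3\eps_1$ contribute at most $O(\eps_1S)$. By \eqref{DQ}, those with $Q(z)>M$ contribute $O(S/\sqrt M)$ in absolute value. Fix a small constant $\eps_1$ and a large constant $M$. By \eqref{DQ} again, $D$ is bounded on
\[
X=\{z\in\xi\cap W_V:D(z)\ge3\eps_1,\ Q(z)\le M\},
\]
so $\E|X|\gg S$. Also $\E|X|^2\ll S^2$. By the Paley--Zygmund inequality, there is a constant $\eps_2>0$ with $\Prob[|X|\ge4\eps_2S]\ge2\eps_2$.

By \eqref{bounded} with a large fixed $m$, a set of area $1$ contains more than $S^\eta$ points with probability $O(S^{-3})$. Apply this to the $O(S^2)$ strips $\{l\le\pi_\omega z\le l+1\}$, $\omega\in E$, $l\in\Z$, that meet $W$. It follows that with probability at least $\eps_2$,
\begin{equation}\label{event}
|X|\ge4\eps_2S,\qquad|\xi'|\le S\log S,\qquad\text{each of these strips contains at most }S^\eta\text{ points of }\xi .
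\end{equation}
Finally, Lemma \ref{thin} and \eqref{DQ} show that for every realization of $\xi$,
\begin{equation}\label{U0}
U_0=\{z\in W:D(z)\ge\eps_1,\ Q(z)\le M+2\}\quad\text{has area at most }S^\eta .
\end{equation}

\medskip\noindent\emph{Step 3: a small part of $\xi'$ suffices.}
Fix a realization satisfying \eqref{event}. Each $P\in\{D,Q\}$ has the form
\[
P(z)=\sum^{\ne}_{\bm z\in(\xi')^\ell}\Psi(z;\bm z),\qquad
|\Psi(z;\bm z)|\ll\Avg_{\omega\in E}\int w(\pi_\omega z-t)\prod_{i=1}^\ell\bm1_{[-A,A]}(\pi_\omega z_i-t)\,dt ,
\]
where $\ell\le2k$ and the Borel function $\Psi$ is the same for all realizations. For $z\in W_V$ and $z'\in\xi'$, \eqref{event} gives
\[
\sum_{\bm z}|\Psi(z;\bm z)|\ll S^{2k\eta},\qquad
\sum_{\bm z\ni z'}|\Psi(z;\bm z)|\ll S^{2k\eta}\Avg_{\omega\in E}w(\pi_\omega z-\pi_\omega z')\ll\frac{S^{2k\eta}}{|E|}.
\]
For the last bound, note that the first coordinates of $z$ and $z'$ differ by at least $1/q$. So the numbers $\pi_\omega z-\pi_\omega z'$, $\omega\in E$, are $1/(\kappa q)$-separated.

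Let $\theta=S^{-2\eta}$. For a finite set $Y\subset W$ put $P_Y(z)=\theta^{-\ell}\sum^{\ne}_{\bm z\in Y^\ell}\Psi(z;\bm z)$. Suppose that $Y$ keeps each point of $\xi'$ independently with probability $\theta$. Then $P_Y(z)$ has mean $P(z)$. Only pairs of tuples with a common point contribute to its variance. For $z\in W_V$, the variance is therefore
\[
\ll\theta^{-2k}S^{4k\eta}/|E|\le S^{8k\eta-\delta/2}=S^{-\delta/4}.
\]
Take $J=\lceil8/\delta\rceil$ independent samples $Y_1,\dots,Y_J$ of this kind, and put
\[
U(Y_1,\dots,Y_J)=\{z\in W_V:D_{Y_i}(z)\ge2\eps_1\text{ and }Q_{Y_i}(z)\le M+1\text{ for all }i\le J\}.
\]
By Chebyshev's inequality, a point of $X$ lies outside this set with probability $O(S^{-\delta/4})$. A point of $W_V\setminus U_0$ lies inside it with probability $O(S^{-J\delta/4})=O(S^{-2})$. The expected total size of the samples is $O(S^{1-2\eta}\log S)$. Put $m_0=\lfloor S^{1-3\eta/2}\rfloor$. By Markov's inequality and \eqref{U0}, there exist $Y_1,\dots,Y_J\subseteq\xi'$ such that $U=U(Y_1,\dots,Y_J)$ satisfies
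\begin{equation}\label{compress}
|Y_1\cup\dots\cup Y_J|\le m_0,\qquad\operatorname{area}(U)\le2S^\eta,\qquad\#(\xi\cap U)\ge2\eps_2S .
\end{equation}

\medskip\noindent\emph{Step 4: counting.}
Let $m_1=m_0\lceil\log S\rceil$. Let $\mathcal Z$ be the number of ways to choose
\begin{itemize}
\item an integer $0\le m\le m_0$ and sets $A_1,\dots,A_J\subseteq\{1,\dots,m\}$, and
\item distinct points $z_1,\dots,z_m,z_1',\dots,z_{m_1}'\in\xi\cap W$,
\end{itemize}
such that, with $Y_i=\{z_l:l\in A_i\}$, the set $U(Y_1,\dots,Y_J)$ has area at most $2S^\eta$ and contains $z_1',\dots,z'_{m_1}$. This set depends only on the $A_i$ and on $z_1,\dots,z_m$. We apply \eqref{bounded} and integrate first over the $z_l'$, which gives
\[
\E\mathcal Z\le\sum_{m\le m_0}2^{Jm}(2Cm_1)^{m+m_1}|W|^m(2S^\eta)^{m_1}\le S^{3m_0}(4Cm_1S^\eta)^{m_1}\le(4e^3Cm_1S^\eta)^{m_1}.
\]
On the other hand, \eqref{compress} shows that $\mathcal Z\ge(\eps_2S)^{m_1}$ on the event \eqref{event}, because $m_1\le\eps_2S$ and $\xi'\cap W_V=\emptyset$. Hence $\E\mathcal Z\ge\eps_2(\eps_2S)^{m_1}$. Since $m_1S^\eta\ll S^{1-\eta/2}\log S=o(S)$, the two bounds contradict each other for large $r$.\qed

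\section{Proof of Theorems \ref{main} and \ref{general}}\label{sec_proof}

\subsection{Avoiding exceptional parameters}

A \emph{regular Cantor set} is a set $\cC=\{\alpha_\omega:\omega\in\{0,1\}^{\N}\}\subset\R$ such that, for some integer $K\ge3$ and some $\kappa\ge1$,
\[
\kappa^{-1}K^{-|\omega\wedge\omega'|}\le|\alpha_\omega-\alpha_{\omega'}|\le\kappa K^{-|\omega\wedge\omega'|}\qquad(\omega\ne\omega').
\]
Such a set is compact. Fixing the first $t$ letters of $\omega$ defines a \emph{$t$-cylinder}. It has diameter at most $\kappa K^{-t}$, and distinct $t$-cylinders are at distance at least $\kappa^{-1}K^{-t}$. For $1\le r\le d$, a \emph{$(d,r)$-obstacle with exponent $c$} is a union of $d$-cylinders, at most $2^{(1-c)r}$ of which lie in any one $(d-r)$-cylinder.

\begin{lem}\label{avoid}
For $c>0$ and $A\ge1$ there is $r_1$ with the following property. Suppose that for each pair $d\ge r\ge r_1$, at most $A$ $(d,r)$-obstacles with exponent $c$ are given in $\cC$. Then $\cC$ contains a regular Cantor set that is disjoint from all of them.
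\end{lem}

\begin{proof}
Choose $T\in\N$ with $\lambda:=2^{-cT/2}\le1/8$, and then $r_1$ with $AT\sum_{r\ge r_1}2^{-cr/2}\le\lambda/8$. Let $\mu$ be the measure that gives each $t$-cylinder mass $2^{-t}$. For a $t$-cylinder $I$ with $T\mid t$, put
\[
\Pi(I)=\sum_{O}\frac{\mu(O\cap I)}{\mu(I)}\,2^{c(d-t)/2},
\]
where $O$ runs through the given $(d,r)$-obstacles with $d-r<t$. Call $I$ \emph{safe} if $\Pi(I)<\lambda$. The $0$-cylinder $\cC$ is safe.

Let $I$ be safe, and average $\Pi$ over the $(t+T)$-cylinders in $I$. The obstacles with $d-r<t$ contribute $\lambda\Pi(I)\le\lambda/8$. Each obstacle with $t\le d-r<t+T$ contributes at most $2^{-cr}2^{cr/2}$, and these terms sum to at most $\lambda/8$. So at least three quarters of the $(t+T)$-cylinders in $I$ are safe. In particular, we can select a safe one in each of the two $(t+1)$-cylinders in $I$.

Iterating this selection gives a regular Cantor set with parameters $K^T$ and $\kappa$. Suppose that one of its points lies in a given $(d,r)$-obstacle. Take $t$ with $T\mid t$ and $d\le t<d+T$. The $t$-cylinder of this point is contained in the obstacle, so it is not safe, a contradiction.
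\end{proof}

\begin{lem}\label{start}
Every uniformly perfect set $F$ contains a regular Cantor set that lies in $\Bad(\gamma)$ for some $\gamma>0$.
\end{lem}

\begin{proof}
Take an integer $K\ge5/\lambda$ and a point $z_\emptyset\in F$. For each word $w$ of length $j$, put $z_{w0}=z_w$, and choose $z_{w1}\in F$ with $\lambda\rho_0K^{-j}\le|z_{w1}-z_w|\le\rho_0K^{-j}$. The limits along infinite words form a regular Cantor set in $F$.

The reduced fractions with denominators $q$ satisfying $K^t\le q^2<K^{t+1}$ are $K^{-t-1}$-separated. Let $O_t$ be the union of the $(t+r)$-cylinders that come within $K^{-t-r}$ of such a fraction. Each $t$-cylinder contains $O_{K,\kappa}(1)$ of them. For large fixed $r$, Lemma \ref{avoid} with $c=1/2$ lets us avoid all $O_t$, $t\ge0$. The resulting set lies in $\Bad(K^{-r})$.
\end{proof}

For $m\in\N$ let $\cN_m=\{\lfloor2^{i/m}\rfloor:i\in\N\}$. In the next two subsections we fix $m$ and a regular Cantor set $\cC\subseteq\Bad(\gamma)$. Implied constants may depend on both.

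\subsection{Fluctuations at large distances}

Let $\phi(y)=\max(1-|y|,0)$ and $\phi_R(y)=R^{-1}\phi(y/R)$. Put
\[
Z_{N,R}(\alpha)=\sum_{(u,y)\in\xi_N^\alpha}\phi_R(y).
\]

\begin{prop}\label{variance}
There is a regular Cantor set $\cC'\subseteq\cC$ such that for all $\alpha\in\cC'$,
\[
\lim_{R\to\infty}\ \limsup_{N\to\infty,\ N\in\cN_m}\E\big(Z_{N,R}(\alpha)-1\big)^2=0 .
\]
\end{prop}

\begin{proof}
Let $\Phi(t)=\widehat\phi(t)=(\sin\pi t/\pi t)^2$ and $\mathsf S(t)=N^{-1}\sum_{n\le N}e(a_nt)$. Let $\alpha_0\in\cC$, $1\le H\le N$ and $|b_n|\le1$. We claim that
\begin{equation}\label{fejer}
\sum_{|h|\le H}\int_{|t|\le2/(HL)}\Big|\sum_{n\le N}b_ne\big(a_n(h\alpha_0+t)\big)\Big|^2dt\ll\frac NL .
\end{equation}
To see this, insert the weights $\Phi(h/(2H))$ and $\Phi(tHL/4)$, extend the ranges to $\Z$ and $\R$, and expand the square. By Poisson summation, only pairs $n,n'$ counted in Proposition \ref{input}(i) contribute, and each contributes $O(1/L)$. The same argument with $H=N$ and without the integral gives
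\begin{equation}\label{trivial}
\sum_{|h-h_0|\le N}|\mathsf S(h\alpha_0)|^2\ll1\qquad(h_0\in\Z).
\end{equation}

Let $R_0$ be a large constant. Let $N\in\cN_m$, and let $H\ge1$ be a power of two with $H\le N/R_0$. Put
\[
V_H(\alpha)=\sum_{H/2<h\le H}|\mathsf S(h\alpha)|^2 .
\]
Let $d_0$ be minimal with $\kappa K^{-d_0}\le1/(H^2L)$, let $d$ be maximal with $\kappa^{-1}K^{-d}\ge1/(Hx)$, and put $r=d-d_0$. Then
\begin{equation}\label{dr}
K^r\asymp N/H,\qquad K^{d+r}\asymp N^2\log N .
\end{equation}
Take points $\alpha_0,\alpha_1,\dots$ from distinct $d$-cylinders inside one $d_0$-cylinder. For $H/2<h\le H$, the numbers $h(\alpha_i-\alpha_0)$ are $1/(2x)$-separated and at most $1/(HL)$ in absolute value. On any interval $J$ of length $1/(2x)$ we have
\[
\max_J|\mathsf S|^2\ll x\int_J\big(|\mathsf S|^2+x^{-2}|\mathsf S'|^2\big).
\]
So \eqref{fejer}, with $b_n=1$ and with $b_n=a_n/x$, yields
\[
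\sum_iV_H(\alpha_i)\ll\frac x{N^2}\cdot\frac NL=1 .
\]
Consequently, each $d_0$-cylinder contains only $O(r^2)$ $d$-cylinders in which some point has $V_H(\alpha)>(\log(N/H))^{-2}$. If $R_0$ is large, these $d$-cylinders form a $(d,r)$-obstacle with exponent $1/2$. By \eqref{dr}, each pair $(d,r)$ arises from $O(1)$ pairs $(N,H)$. For large $R_0$, Lemma \ref{avoid} thus provides $\cC'$ on which
\begin{equation}\label{VH}
V_H(\alpha)\le(\log(N/H))^{-2}\qquad\text{for all such }N\text{ and }H.
\end{equation}

By Poisson summation and Parseval's identity,
\[
\E(Z_{N,R}(\alpha)-1)^2=2\sum_{h\ge1}\Phi(hR/N)^2|\mathsf S(h\alpha)|^2 .
\]
For large $R$, the terms with $h\le N/\sqrt R$ contribute $O(1/\log R)$ by \eqref{VH}. The other terms contribute $O(R^{-2})$ by \eqref{trivial} and $\Phi(t)\le t^{-2}$.
\end{proof}

\subsection{Correlations at the scale of the mean gap}

For real $f_0,\dots,f_k\in C_c(\R)$ put
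\[
\cT_N(\alpha;f_0,\dots,f_k)=\E\sum^{\ne}_{z_0,\dots,z_k\in\xi_N^\alpha}\prod_{i=0}^kf_i(y_i),\qquad z_i=(u_i,y_i).
\]

\begin{prop}\label{local}
Let $\eps>0$ and $k\ge1$, and let $\psi,f_1,\dots,f_k\in C_c(\R)$ be real with $\int\psi=0$. There is a regular Cantor set $\cC'\subseteq\cC$ such that $|\cT_N(\alpha;\psi,f_1,\dots,f_k)|\le\eps$ for all $\alpha\in\cC'$ and all large $N\in\cN_m$.
\end{prop}

\begin{proof}
Define $d=d(N)$ by $K^d\le Nx<K^{d+1}$. Each value of $d$ arises from $O(1)$ elements $N\in\cN_m$. Take $c$ from Theorem \ref{proj}. Fix $r$ large enough for Lemma \ref{avoid}, and for Theorem \ref{proj} with $C_1,\kappa K,\eps/2$ in place of $C,\kappa,\eps$. Let $O_N$ be the union of the $d$-cylinders that contain a point with $|\cT_N|>\eps$. By Lemma \ref{avoid}, it suffices to show that $O_N$ is a $(d,r)$-obstacle with exponent $c$ for all large $N$.

Suppose that this fails for infinitely many $N$. For each of them, take a $(d-r)$-cylinder containing more than $2^{(1-c)r}$ of the $d$-cylinders of $O_N$. In each of its $d$-cylinders, indexed by $\omega\in\{0,1\}^r$, choose a point $\alpha_{N,\omega}$, with $|\cT_N|>\eps$ whenever possible. Let $\alpha_N$ be one of these points. The numbers $s_{N,\omega}=Nx(\alpha_{N,\omega}-\alpha_N)$ form a $(K,\kappa K)$-tree of depth $r$, and
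\begin{equation}\label{shear}
\cT_N(\alpha_{N,\omega};\psi,f_1,\dots,f_k)=\E\sum^{\ne}_{z_0,\dots,z_k\in\xi_N^{\alpha_N}}\psi(\pi_{s_{N,\omega}}z_0)\prod_{i=1}^kf_i(\pi_{s_{N,\omega}}z_i).
\end{equation}

By Proposition \ref{input}(ii), every moment of the number of points of $\xi_N^{\alpha_N}$ in a fixed compact set is bounded. So along a subsequence, $\xi_N^{\alpha_N}$ converges in distribution, in the vague topology, to a point process $\xi$. The expectations of $\sum^{\ne}F$ converge as well for continuous compactly supported $F$, by uniform integrability. In particular, $\xi$ is $C_1$-bounded. It has no multiple points, by \eqref{bounded} for pairs.

After passing to a further subsequence, the $s_{N,\omega}$ converge to a $(K,\kappa K)$-tree $(s_\omega)$, and the set of $\omega$ with $|\cT_N|>\eps$ does not depend on $N$. The test functions in \eqref{shear} then converge uniformly and are supported in a common compact set. In the limit, more than $2^{(1-c)r}$ of the expectations in Theorem \ref{proj} are at least $\eps$ in absolute value. This contradicts that theorem.
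\end{proof}

\subsection{Completion of the proofs}

Let $F$ be uniformly perfect. Let $\mathcal D$ be the countable set of piecewise linear functions in $C_c(\R)$ with finitely many nodes, all rational, and with rational values at the nodes. Start from the Cantor set of Lemma \ref{start}. Apply, one after another, Proposition \ref{variance} for every $m$, and Proposition \ref{local} for every $m$, every $k$, every rational $\eps>0$ and all admissible functions in $\mathcal D$. This produces a decreasing sequence of non-empty compact subsets of $F\cap\Bad(\gamma)$. We show that $(a_n\alpha)$ is Poissonian for any $\alpha$ in their intersection, and drop $\alpha$ from the notation.

Fix $m$. We claim that for all $k\ge0$ and $f_0,\dots,f_k\in\mathcal D$,
\begin{equation}\label{product}
\cT_N(f_0,\dots,f_k)\longrightarrow\prod_{i=0}^k\int f_i\qquad(N\to\infty,\ N\in\cN_m).
\end{equation}
For $k=0$ the two sides are equal. Let $k\ge1$ and $R\in\N$. The function $\psi=f_0-(\int f_0)\phi_R$ lies in $\mathcal D$ and has integral $0$, so $\cT_N(\psi,f_1,\dots,f_k)\to0$. Put $X_N=\sum^{\ne}f_1(y_1)\cdots f_k(y_k)$, summed over $\xi_N^\alpha$. Proposition \ref{input}(ii) gives $\E X_N^2\ll1$. Since $0\le\phi_R\le1/R$, it also gives
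\[
\cT_N(\phi_R,f_1,\dots,f_k)=\E[Z_{N,R}X_N]+O(1/R).
\]
By Cauchy--Schwarz,
\[
\cT_N(f_0,\dots,f_k)=\Big(\int f_0\Big)\cT_N(f_1,\dots,f_k)+O\Big(\frac1R+\big(\E(Z_{N,R}-1)^2\big)^{1/2}\Big)+o(1),
\]
where the implied constant does not depend on $R$. Letting $N\to\infty$ and then $R\to\infty$ proves \eqref{product} by induction.

Indicator functions of boxes can be approximated from above and below by products of functions in $\mathcal D$. Hence for every bounded Jordan measurable $B\subset\R^k$, the expected number of $k$-tuples of distinct points of $\xi_N^\alpha$ with $(y_1,\dots,y_k)\in B$ tends to $\vol(B)$ along $\cN_m$. For
\[
B=\{\bm y:0\le y_1<1,\ (y_1-y_2,\dots,y_1-y_k)\in\bm R\}
\]
and large $N$, this expected number equals $R_k(\bm R,N)$. So $R_k(\bm R,N)\to\vol(\bm R)$ along every $\cN_m$.

To pass to all $N$, shrink and enlarge $\bm R$ slightly to rectangles $\bm R^-$ and $\bm R^+$. Let $m$ be large, and let $N_1\le N\le N_2$ with $N_1,N_2$ consecutive elements of $\cN_m$. For large $N$,
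\[
N_1R_k(\bm R^-,N_1)\le NR_k(\bm R,N)\le N_2R_k(\bm R^+,N_2).
\]
Since $N_2/N_1\to2^{1/m}$, it follows that $R_k(\bm R,N)\to\vol(\bm R)$.

We have shown that the set of badly approximable $\alpha$ for which $(a_n\alpha)$ is Poissonian meets every uniformly perfect set. This set is Borel, since it suffices to test rational rectangles. Ahlfors regular sets of positive dimension are uniformly perfect. The remaining assertions now follow from two known results.
\begin{itemize}
\item A Borel subset of $\R$ that meets every Ahlfors regular set of positive dimension is absolute winning. Indeed, by \cite[Section 1.2]{BHNS} such a set is $c$-potential winning for every $c>0$, and this implies absolute winning by \cite[Theorem C.8]{FSU}.
\item An absolute winning subset of $\R$ meets every Ahlfors regular set $F$ of positive dimension in a set of dimension $\dim_HF$; see \cite{BFKRW,BHNS}.
\end{itemize}
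This proves Theorem \ref{general}. Theorem \ref{main} is the case $a_n=p_n$, for which \eqref{hyp} holds with $\vartheta=1$ by Chebyshev's estimate.\qed

\end{document}
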